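\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\step}[1]{\smallskip\noindent{\it #1}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title{Nonseparable superintegrable potentials of arbitrary order in the Euclidean plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
All classical superintegrable potentials in the real Euclidean plane that do not allow separation of variables are determined. The integrals of motion are polynomials in the momenta, and no bound is placed on their order. Up to a Euclidean motion, such a potential is $g_1yx^{-2/3}+g_2x^{2/3}+g_3y$, where the constants satisfy a resonance condition involving two integers. The case $g_2=g_3=0$ is the example of Post and Winternitz. The other cases form an infinite family in which the order of the integrals is unbounded. Every superintegrable potential outside this list has a second-order integral.
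\end{abstract}

\section{Introduction}

The aim of this article is to decide, for integrals of all orders at once, when a superintegrable system in the Euclidean plane allows separation of variables. We shall see that it always does, except for one explicit family.

We consider classical Hamiltonians
\begin{equation}\label{H}
H=\tfrac12(p_1^2+p_2^2)+V(x,y),
\end{equation}
with $V$ real analytic on a domain of $E_2$. An integral of order $N$ is a polynomial of degree $N$ in the momenta, with analytic coefficients, that Poisson commutes with $H$. The potential is \emph{superintegrable} if there are three functionally independent integrals, $H$ included. It is \emph{separable} if it has an integral of order at most two that is independent of $H$. This is equivalent to separation in Cartesian, polar, parabolic or elliptic coordinates \cite{MPW}.

The potentials with two additional second-order integrals were found in 1965 \cite{FMSUW}. Post and Winternitz \cite{PW15} gave the determining equations for an integral of any order $N$. These equations are nonlinear, and the classification programme built on them assumes from the start that the potential is separable. It has been carried out for $N=3$ in Cartesian, polar and parabolic coordinates \cite{Gravel,TW,PPW}. For higher $N$ there are many infinite families and partial classifications, again of separable potentials \cite{TTW,EWY,GT,ELW,MW}.

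Little is known without this assumption. There are families in the complex plane \cite{MPT}. In the real plane the only nonseparable example known to us is the potential $yx^{-2/3}$ of Post and Winternitz \cite{PW11}, which has integrals of orders three and four (see also \cite{CCR}). We show that it belongs to an infinite family of nonseparable superintegrable potentials and that there are no others.

The proof does not solve the determining equations. It shows that the potential and the trajectories are algebraic and then studies the complex singularities of $V$. Several of its tools come from the theory of nonintegrability. These are the use of monodromy and variational equations \cite{Ziglin,MRS,MPY}, the independent scaling of isotropic coordinates \cite{CMP}, and two ideas of Combot \cite{Combot}: to work at a real extremum of a homogeneous potential, and to compare two potentials at the first order where they differ. The dimension count at the start of Section 3 was used for geodesic flows by Matveev \cite{Matveev}.

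The article is arranged as follows. Section 2 states the classification and constructs the nonseparable family. Section 3 proves algebraicity and derives conditions on periods. Section 4 applies them to singular curves and homogeneous potentials. Sections 5 and 6 treat the two cases into which the classification then falls. Section 7 contains the conclusions.

\section{The nonseparable superintegrable potentials}

\begin{theorem}\label{main}
A superintegrable potential in $E_2$ is nonseparable if and only if, up to a Euclidean motion and an additive constant,
\begin{equation}\label{fam}
V=g_1\,y\,x^{-2/3}+g_2\,x^{2/3}+g_3\,y,\qquad g_1\ne0,
\end{equation}
and there are coprime integers $m>n\ge1$ such that
\begin{equation}\label{res}
16m^2n^2g_2^2=9(m^2+n^2)^2g_1g_3 .
\end{equation}
\end{theorem}

That $V$ must have the form (\ref{fam}) is proved in Sections 3--6. The rest of Theorem \ref{main} is contained in the next statement.

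\begin{theorem}\label{family}
The potential (\ref{fam}) is nonseparable. It is superintegrable exactly when (\ref{res}) holds. For each $N$, only finitely many ratios $m:n$ (with $g_3\neq0$) give a potential with three independent integrals of order at most $N$.
\end{theorem}

\pf The condition for a second-order integral is a linear equation for $V$ with polynomial coefficients. The three terms of (\ref{fam}) transform differently under $x\to e^{2\pi i}x$, so each would satisfy it separately. This is impossible for the first term \cite{PW11}.

Define a new time by $d\tau=x^{-2/3}dt$, and put
\[
Z_\lambda=p_1^2+2g_1yx^{-2/3}+2g_2x^{2/3}+3\lambda x^{1/3}p_1+\frac92\lambda^2x^{2/3}+\frac{2g_1}{\lambda}p_2-\frac{2g_1^2}{\lambda^2}.
\]
The equations of motion give
\begin{equation}\label{Z}
\frac{dZ_\lambda}{d\tau}=\lambda Z_\lambda-\frac{\Delta(\lambda)}{2\lambda},\qquad \Delta(\lambda)=9\lambda^4+8g_2\lambda^2+4g_1g_3 .
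\end{equation}
For $g_3\neq0$, condition (\ref{res}) says that the roots of $\Delta$ are $\pm m\lambda_0$ and $\pm n\lambda_0$. By the Vandermonde determinant, the four corresponding functions $Z_\lambda$ are local coordinates on the complex phase space. Hence
\begin{equation}\label{ints}
Z_{m\lambda_0}Z_{-m\lambda_0},\qquad Z_{n\lambda_0}Z_{-n\lambda_0},\qquad Z_{m\lambda_0}^{\,n}Z_{-n\lambda_0}^{\,m}
\end{equation}
are independent integrals, of orders $4$, $4$ and $2(m+n)$. Their real and imaginary parts give real ones. For $g_3=0$, condition (\ref{res}) means $g_2=0$, which is the system of \cite{PW11}.

Conversely, the trajectories of a superintegrable potential are algebraic curves (Lemma \ref{alg} below). For each nonzero root $\lambda$, the function $Z_\lambda=Ce^{\lambda\tau}$ is algebraic on them. So the ratios of nonzero roots are rational, and $\tau$ is not algebraic. This excludes a nonzero double root, for which $\partial_\lambda Z_\lambda/Z_\lambda=\tau+{\rm const}$. It also excludes $g_3=0\ne g_2$, for which $p_2=-g_1\tau+{\rm const}$.

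Finally, the coefficients of an integral of order $N$ are obtained by integrating the determining equations. Being algebraic, they are polynomials in $x^{\pm1/3}$ and $y$, of degree bounded in terms of $N$. So the degree of the trajectories is bounded in terms of $N$. Near the complex equilibrium with $x^{2/3}=-g_1/g_3$ they tend, after rescaling, to Lissajous curves of degree at least $m$. Q.E.D.

\begin{corollary}
Every superintegrable potential in $E_2$ has an integral of order at most four that is independent of $H$. If it has an equilibrium or a periodic trajectory, it is separable.
\end{corollary}

\pf For the second statement, (\ref{res}) gives $g_1g_3\ge0$, so $\dot p_2=-g_1x^{-2/3}-g_3$ never vanishes on a real trajectory. The first follows from (\ref{ints}) and \cite{PW11}. Q.E.D.

\medskip
Two comments are in order.
\begin{enumerate}
\item The potentials (\ref{fam}) are related to the Holt potentials with quartic integrals \cite{Hietarinta}. We are not aware that their superintegrability has been observed for $g_3\ne0$.
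\item The integrals (\ref{ints}) have quantum counterparts if $-5\hbar^2/(72x^2)$ is added to $V$, as in \cite{PW11}. Put $u=x^{2/3}$ and $v=\frac12\hat p_2^2+g_3y-E$. Conjugation by $u^{1/4}$ turns $u(\hat H-E)$ into $\frac29\hat p_u^2+uv+g_1y+g_2u^2$. Its commutators with $u,\hat p_u,v,\hat p_2$ are the classical ones, so it commutes with the products (\ref{ints}) written in these variables. One then replaces $E$ by $\hat H$ on the right, as in coupling constant metamorphosis \cite{HGDR}.
\end{enumerate}

\section{Algebraic trajectories and their periods}

From now on $V$ is nonconstant, all variables are complex, and $\N=\{0,1,2,\dots\}$. We write $r,\theta$ for polar coordinates and $z,w$ for isotropic coordinates (multiples of $x\pm iy$, with $H=p_zp_w+V$). They are centred at the point under discussion. The lines $z={\rm const}$ and $w={\rm const}$ are called isotropic.

Let $V$ be superintegrable, let $\cA$ be its algebra of integrals, and let $\cA_N$ be the space of those of order at most $N$. By \cite[Theorem 1]{PW15}, the even and odd parts of an integral are integrals, and its leading part is a polynomial in $p_1,p_2$ and $L_3=xp_2-yp_1$. So $\dim\cA_N$ grows exactly like $N^3$, and $\cA$ has transcendence degree three. The algebra of leading parts has the same growth. It also has transcendence degree three, since otherwise it would restrict injectively to a generic plane and grow like $N^2$ at most. We can therefore choose integrals $X_1=H,X_2,X_3$ of definite parity with independent leading parts.

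\begin{lemma}\label{alg}
A superintegrable potential and the coefficients of its integrals are algebraic functions. Its trajectories lie on algebraic curves of bounded degree.
\end{lemma}

\pf Let $\cM$ be the field of meromorphic germs at a point. An element of $\cM$ is algebraic if it is annihilated by every derivation $\delta$ of $\cM$ that vanishes on $\C(x,y)$. Fix such a $\delta$ and put $\delta p_i=0$. There is a vector field
\[
Y=a_1\partial_{p_1}+a_2\partial_{p_2}+a_3\partial_x+a_4\partial_y,\qquad a_i\in\cM(p_1,p_2),
\]
unique modulo the Hamiltonian field, with $YX_i=\delta X_i$. Then $Y=\delta$ on every function algebraic over $\cA$.

We claim that $Y$ can be chosen regular at a generic point of any given irreducible hypersurface $\cD=\{P=0\}$, $P\in\cM[p_1,p_2]$. Since $\delta$ preserves regularity, it is enough to find three functions algebraic over $\cA$ that are regular and have independent differentials there. If the $X_i$ do not serve, the nonzero integral $\{X_2,X_3\}$ vanishes on $\cD$, to some order $e$, and $\cD$ is invariant. Let $K$ be the field of restrictions to $\cD$ of quotients of integrals. If $K$ has two functionally independent elements, we take them together with $\{X_2,X_3\}^{1/e}$.

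Suppose it does not. Let $\cD_q$ be the curve of momenta in $\cD$ over a point $q$. If some element of $K$ is nonconstant on $\cD_q$, all the others are functions of it, and restriction to $\cD_q$ shows that these functions are algebraic. If not, then $K=\C$. Indeed, a nonconstant $f\in K$ would give $p\cdot\nabla f(q)=0$ on $\cD_q$, and this line would be isotropic because $H$ is constant on it. But $p_z=0$ or $p_w=0$ is not invariant for a real nonconstant $V$. Thus $K$ has transcendence degree at most one.

Choose quotients of integrals $f_1,f_2,f_3$, regular along $\cD$, for which $df_1\wedge df_2\wedge df_3$ vanishes on $\cD$ to the least order. Replacing two of them by their minimal polynomial relations on $\cD$ does not change this order. So we may assume that $f_2$ and $f_3$ vanish on $\cD$ and that $f_3/f_2$ is regular. The triple $f_1,f_2,f_3/f_2$ has a smaller order. This contradiction proves the claim.

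It follows that $p_2a_3-p_1a_4$, which does not depend on the choice of $Y$, is a polynomial in the momenta. Now $\delta$ lowers the order of each $X_i$ by at least two. By Cramer's rule, $p_2a_3-p_1a_4$ has negative degree, so it is zero. We may then take $a_3=a_4=0$, and $a_1,a_2$ are in turn polynomials of negative degree. Hence $\delta=0$ on $\cA$.

A generic trajectory lies in a level curve of three fixed algebraic functions, so its degree is bounded. The other trajectories are limits of generic ones. Q.E.D.

\medskip
We call a complex algebraic potential \emph{admissible} if its trajectories lie on algebraic curves of bounded degree. All its branches then have this property. A \emph{period} of a differential on a trajectory is its integral over a loop that is closed on its Riemann surface. Periods are \emph{constant} if they do not change when the trajectory and the loop are deformed at fixed energy $E$.

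\begin{lemma}\label{lim}
Let $h_\epsilon(t,x,p)$ be algebraic Hamiltonians with one degree of freedom and a bounded number of branches, whose solutions $x(t)$ are algebraic of bounded degree. Suppose $h_\epsilon\to h_0$ as $\epsilon\to0$, with $\partial_p^2h_0\neq0$.
\begin{enumerate}
\item The solutions of $h_0$ are algebraic of bounded degree.
\item If $Q_\epsilon(t,x,p)$ has a bounded number of branches and $\epsilon^{-s}dQ_\epsilon/dt\to R$, then the periods of $R\,dt$ on these solutions vanish.
\item If $\tilde h_\epsilon$ is a second such family and $\epsilon^{-s}(h_\epsilon-\tilde h_\epsilon)\to W$ with $s>0$, then the periods of $W\,dt$ are constant.
\end{enumerate}
\end{lemma}

\pf For (i), take a limit of normalized polynomial equations. Now fix a loop on a solution of $h_0$. The numbers of branches are bounded, so all nearby solutions of $h_\epsilon$ close up over a fixed multiple of the loop, and $\oint dQ_\epsilon=0$. This gives (ii). For (iii), let $Q_\epsilon$ be either initial value of the solution of $\tilde h_\epsilon$ through $(t,x,p)$. It is single-valued along the multiple loop, and (ii) gives $\{Q_0,\oint W\,dt\}=0$. Q.E.D.

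\medskip
We apply the lemma to rescalings of $h=-\sqrt{2(E-V)-p_1^2}$, which governs the trajectories $x(y)$. The following limits will be used.
\begin{itemize}
\item The first term in the expansion of $V$ into homogeneous terms, at a point or at infinity, is admissible. Constants are disregarded. Since $z$ and $w$ can be scaled separately, so is the dominant term for any weights of $z$ and $w$.
\item In a \emph{narrow limit} the scale of $x$ is much smaller than that of $y$, and $E\gg V$. The equation becomes $d^2x/dy^2=-V_x/(2E)$.
\item The variational equation along a trajectory has algebraic solutions.
\end{itemize}
To \emph{compare} two admissible potentials with the same limit is to apply Lemma \ref{lim}(iii). Then $W$ is the first term of their difference and $t$ is the time. Usually they are two branches of $V$. The constancy of periods persists in any further limit.

\begin{lemma}\label{lines}
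Let $V$ be admissible. On a nonisotropic straight line with arc length $t$, let $A=A_V$ be a primitive of $\nabla V\,dt$ with tangential component $V$. Then $A$ is single-valued on the Riemann surface of $V$, and the periods
\begin{equation}\label{two}
\oint V\,dt,\qquad \oint A\cdot A\,dt
\end{equation}
do not change when the line is deformed.
\end{lemma}

\pf For large $E$, the trajectories near the line close up over a multiple of the loop. Their normal displacement $\eta$ satisfies $\eta'=-A_\perp/(2E)+O(E^{-2})$. Closed extremals in a family have the same action, and
\[
\oint\sqrt{1-V/E}\,ds=-\frac1{2E}\oint V\,dt-\frac1{8E^2}\oint A\cdot A\,dt+O(E^{-3}).\qquad\text{Q.E.D.}
\]

Periods will be evaluated on Pochhammer loops, that is, commutators of loops around two points. A differential holomorphic at one of the two points has period zero, and
\begin{equation}\label{beta}
\oint t^\nu(1-t)^\gamma dt=\frac{C}{\Gamma(-\nu)\Gamma(-\gamma)\Gamma(\nu+\gamma+2)},\qquad C\ne0 .
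\end{equation}
Letting the two points approach each other and integrating term by term gives the following lemma.

\begin{lemma}\label{B}
\begin{enumerate}
\item Let $c(t)$ be algebraic and $\gamma\notin\N$. Suppose that the periods of $c(t)(t-t_1)^\gamma dt$ do not depend on $t_1$. Then every exponent $\nu\notin\N$ in a Puiseux series of $c$ at a finite point satisfies $\nu+\gamma+1\in-\N$. If the periods vanish, then $\nu+\gamma+2\in-\N$.
\item Let a trajectory be simply tangent to a curve $\xi=0$, along which $W\sim\xi^\beta$ with $\beta\notin\Z$. If the periods of $W\,dt$ are constant, then $\beta\in-\frac12-\N$.
\end{enumerate}
\end{lemma}

\section{Singular curves and homogeneous potentials}

\subsection{Singular curves}

Put $\Lambda=\{1/n: n\ge1\}\cup\{-2/k: k\ge1\text{ odd}\}$. If the solutions of $x''=-cx^{\alpha-1}$ ($c\alpha\neq0$) are algebraic, so is $\int(1-x^\alpha)^{-1/2}dx$, and (\ref{beta}) gives $\alpha\in\Lambda$. Up to scaling, the general solution is then
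\begin{equation}\label{par}
x=(1-s^2)^{1/|\alpha|},\qquad dt=(1-s^2)^{n-1}ds,
\end{equation}
where $n=1/\alpha$ or $n=(k+1)/2$.

\begin{lemma}\label{sing}
Let $V$ be admissible.
\begin{enumerate}
\item Let $V=V_0(y)+c(y)x^\alpha+\cdots$ as $x\to0$, where $\alpha$ is the lowest nonzero exponent. If $\alpha<2$ or $V_0$ is constant, then $\alpha\in\Lambda$.
\item Every singular curve of $V$ is a straight line. Along a nonisotropic one, $\alpha\ne1$.
\item If $\alpha=-2/k$, then $V$ is a series in $x^{2/k}$. If $k=1$, then $c$ is constant.
\end{enumerate}
\end{lemma}

\pf (i) At a generic point of the line take $x\sim\epsilon$, $y\sim\epsilon_1$ and $E-V_0\sim\epsilon_1^2\epsilon^{\alpha-2}$, where $\epsilon_1$ is a small positive power of $\epsilon$. The narrow limit is $x''=-cx^{\alpha-1}$.

(ii) At a generic point of a singular curve that is not an isotropic line, write it as $\xi=x-\frac12by^2-\cdots=0$. Expand $V$ in powers of $\xi$, and scale $x\sim\epsilon^2$, $y\sim\epsilon$. If $\alpha<1$, take $E\sim\epsilon^{2\alpha-2}$. The limit is $\xi''=-b-c\xi^{\alpha-1}$. For $b\neq0$ it has an equilibrium whose variational equation has exponential solutions, so $b=0$.

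If $\alpha\ge1$, keep $E$ fixed. The limit is $\xi''=-b-V_x/(2E-2V)$, a constant. Compare $V$ with its continuation around the curve. By Lemma \ref{B}(ii) this constant vanishes for all $E$. Hence $b=0$ and $V_x=0$ on the curve.

(iii) Compare $V$ with $V(e^{k\pi i}x,y)$ in the limit used in (i). A first difference $x^\gamma$, $\gamma>\alpha$, gives the differential $(1-s^2)^\nu ds$ on (\ref{par}), with $\nu>-1$ and $\nu\notin\Z$. Its period is nonzero, and scales as the power $(\gamma+1)/\alpha-\frac12\neq0$ of the energy of the $x$-motion. So there is no difference. For $k=1$ the residue of $V\,dt$ is proportional to $c'(y)$, and Lemma \ref{lines} gives $c'=0$. Q.E.D.

\medskip
There are thus two kinds of nonisotropic singular lines. On a \emph{mirror}, $V$ is $g/x^2$ plus a holomorphic function even in $x$. On a \emph{branch line}, $V$ is branched. No exponent along a branch line lies in $-\frac12-\N$. So Lemma \ref{B}(ii) gives the following rule.

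\begin{quote}
{\bf Tangency rule.} If a limit of $V$ is holomorphic along a branch line, its trajectories cannot be simply tangent to that line.
\end{quote}

\subsection{Homogeneous potentials}

\begin{lemma}\label{low}
Suppose that the expansion of a superintegrable potential at a point begins with a term $V_\kappa$ of degree $\kappa<-2$. Then $V_\kappa=cz^aw^b$ with $a\ne b$.
\end{lemma}

\pf Expand the integrals under $q\to\epsilon q$, $p\to\epsilon^{\kappa/2}p$. Their first terms are homogeneous integrals of $H_\kappa=p_zp_w+V_\kappa$, and passing to them preserves $\dim\cA_N$. Give $L_3$ weight one. The momenta have weight $\kappa/(\kappa+2)>1$, so the order of a homogeneous integral is at most its weight. If each weight space had dimension at most one modulo $H_\kappa$, the growth would be $O(N^2)$. So there are integrals $X,X'$ of the same weight $d$ that are not proportional on $\Sigma=\{H_\kappa=0\}$. Taking powers, we make $d$ an integer.

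The variety $\Sigma$ is fibred by the conics $p_z=\zeta$, $p_w=-V_\kappa/\zeta$. Consider the integrals on $\Sigma$ of weight zero that are algebraic in $q$ and rational in $\zeta$. They form a field of transcendence degree one, which restricts injectively to a generic conic. By L\"uroth's theorem it is $\C(f)$.

Contract the symplectic form with the scaling field. The result annihilates both the flow and the scaling on $\Sigma$, so it equals $I\,df$, where $I$ is an integral of weight one. On a conic it is a constant multiple of $d\sigma$, where $\sigma=zp_z+wp_w$. The form $d\sigma$ has double poles at the ends $\zeta=0,\infty$ and simple zeros where $L_3=0$. Since $X/I^d\in\C(f)$, we have
\[
X=(d\sigma)^d\,f^*\varrho
\]
on each conic, where $\varrho$ is a fixed meromorphic section of $(T\mathbb P^1)^{\otimes d}$. Its orders $\varrho_c$ at the points $c\in\mathbb P^1$ add up to $2d$.

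If $f$ is constant on a component of $L_3=0$, that component is invariant and $V_\kappa=cr^\kappa$. The variational equation $\eta_{\theta\theta}+(\kappa+2)\eta=0$ of a circular orbit excludes this. So on a generic conic we may assume $\varrho_c=0$ at the values of $f$ where $L_3=0$. At a point with $f=c$ and ramification index $e$,
\[
\operatorname{ord}X=d\operatorname{ord}(d\sigma)+e\varrho_c-d(e-1).
\]
Now $X$ has poles only at the ends, of order at most $d$. This gives $\varrho_c\ge d$ at an end, $e\le2$ where $L_3=0$, and $\varrho_c\ge d(1-1/e)$ elsewhere.

The same bounds hold for $X'$, so they add up to less than $2d$. Hence $f$ has the same value at both ends, say $\infty$. Away from $L_3=0$ it has at most one other critical value, say $0$. The integral $d\sigma/d\log f$ is therefore regular except for simple poles at the ends. It equals $zp_z/e+wp_w/e'$ plus a function of $q$, where $e,e'$ are the indices at the ends. Its conservation gives
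\[
(z\partial_z+1)V_\kappa/e+(w\partial_w+1)V_\kappa/e'=0 .
\]
Since $V_\kappa$ is homogeneous with $\kappa\ne-2$, it is a monomial with $a\ne b$. Q.E.D.

\begin{lemma}\label{high}
No homogeneous potential $V=\frac12y^\kappa\,(1+O(x^2/y^2))$ with $\kappa>2$ is admissible.
\end{lemma}

\pf Suppose it is. On $x=0$ we take $\dot y^2=1-y^\kappa$. The variational equation is $\ddot\eta=-\omega\eta$, with $\omega=by^{\kappa-2}$. In the variable $y^\kappa$ it is hypergeometric, with exponent differences $\nu=1/\kappa$, $\frac12$ and $\mu$, where $\kappa^2\mu^2=(\kappa/2-1)^2+4b$. Its solutions are algebraic. By Schwarz's list \cite{Schwarz}, either $\mu\in\frac12+\Z$, or the distances of $\nu$ and $\mu$ from $\Z$ form one of the pairs
\[
\{\tfrac13,\tfrac13\},\quad\{\tfrac13,\tfrac14\},\quad\{\tfrac13,\tfrac15\},\quad\{\tfrac13,\tfrac25\},\quad\{\tfrac15,\tfrac25\}.
\]
In every case
\begin{equation}\label{sch}
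b>0,\qquad \nu+l\mu\notin\tfrac12+\Z\quad(l\in\Z).
\end{equation}

Suppose first that $V$ is branched along $x=0$, with first branched term $y^mx^\gamma$. Lemmas \ref{lines} and \ref{B} give $m\in\N$, so $\kappa\notin\Z$. Comparing branches shows that $y^m\eta^\gamma dt$ has no periods. Take the solutions $\eta_0=1+\cdots$ and $\eta_1=y+\cdots$ at $y=0$, and put $s=\eta_1/\eta_0$. The differential becomes $y^m\eta_0^{\gamma+2}(s-s_1)^\gamma ds$, and
\[
y^m\eta_0^{\gamma+2}=s^m-\Big(\frac{(\kappa+2)b}{\kappa(\kappa-1)}+\frac{m(\kappa/2-b)}{\kappa(\kappa+1)}\Big)s^{m+\kappa}+\cdots .
\]
The bracket is positive since $0\le m<\kappa$. This contradicts Lemma \ref{B}(i), so $V$ is holomorphic along $x=0$.

We next show that $\varphi\,\eta^jdt$ has a nonzero period for some $\eta$ in two cases: $j=3$ with $\varphi=y^{\kappa-3}$, and $j=4$ with $\varphi=y^{2\kappa-4}+cy^{\kappa-4}$. Otherwise, averaging over the monodromy gives a primitive that is a form of degree $j$ in $\eta,\dot\eta$. Its coefficients are polynomials in $\dot y$ and fractional powers of $y^{\pm1}$. The coefficient $h$ of $\dot\eta^j$ satisfies $Lh=\varphi$, where $L$ is the operator of order $j+1$ in $t$ that annihilates products of $j$ solutions.

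We may keep in $h$ only the terms $\dot y^{j-3}y^{1+\kappa i}$, $i\in\Z$. The lowest power of $y$ in $Lh$ shows that $i\ge0$. The highest power is then higher than any in $\varphi$, so its coefficient vanishes. This means that $h$ grows at $y=\infty$ like a product of $j$ solutions. Their exponents are $(2-\kappa)/4\pm\kappa\mu/2$, and we obtain a relation excluded by (\ref{sch}).

Comparing $V$ with $V(-x,y)$ now shows that $V$ has no term in $x^3$. Finally, compare the Hamiltonian of the trajectories with its quadratic part. The first difference is $(vy^{\kappa-4}\eta^4+\frac12e^2/\dot y^2)\,dt$, where $v$ is a constant and $e=\frac12(\dot\eta^2+\omega\eta^2)$. Use $\frac d{dt}(y/\dot y)=1-\frac\kappa2+\frac\kappa2\dot y^{-2}$ and integrate by parts. Modulo derivatives,
\[
\frac{\kappa e^2}{2\dot y^2}\equiv\frac{\kappa-2}{8}(\dot\eta^2+\omega\eta^2)(\dot\eta^2-3\omega\eta^2)\equiv\frac{\kappa-2}{96}(\ddot\omega-32\omega^2)\eta^4 .
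\]
The coefficient of $y^{2\kappa-4}$ in $\ddot\omega-32\omega^2$ is $-\frac32b(\kappa-2)^2-32b^2\ne0$. So there is a nonzero period of degree four in $\eta$, a contradiction. Q.E.D.

\subsection{Singularities on isotropic lines}

A monomial $z^aw^b$ is a \emph{$z$-term} if $a\notin\Z$ and $b\in\N$. A \emph{$w$-term} is defined symmetrically. If a sum of monomials has constant periods $\oint V\,dt$ on lines, so does each monomial, by scaling $z$ and $w$. Formula (\ref{beta}) and residues then give two facts.
\begin{itemize}
\item If $a+b>-2$, then $z^aw^b$ is a polynomial, a $z$-term, a $w$-term or a multiple of $1/r$.
\item If $a,b\notin\N$, then $a+b$ is a negative integer.
\end{itemize}

\begin{lemma}\label{mono}
\begin{enumerate}
\item An admissible $z$-term of degree greater than $-2$ has $a>-2$. It is not $z^{-3/2}w$.
\item Suppose that $z^aw^bdt$, $a\notin\Z$, has constant periods on the trajectories of the potential $w^m$, $m\ne0,-1$. Then $a\in-\frac12-\N$ and $m\ne2$. If $m=1$, then $b\in\N$. If $m=-2$, then $b\notin\N$. If $m\notin\Z$, then $1/m\in\Z$.
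\end{enumerate}
\end{lemma}

\pf (i) We may assume $a<-1$ and $b\ge1$. In the coordinates $z^{a+1},w^{b+1}$, the Jacobi metric $(E-z^aw^b)\,dz\,dw$ is that of the monomial with exponents $-a/(a+1)$ and $-b/(b+1)$. This monomial is admissible and both its exponents are negative. Hence $\frac1{a+1}+\frac1{b+1}\in\Z$, which fails in the cases named.

(ii) The trajectories are $z=\lambda(\Phi-s)$, with $\Phi=w-w^{m+1}/(m+1)$ and $dt=\sqrt\lambda\,dw$. Apply Lemma \ref{B}(i) to $G=w^b/(1-w^m)$ as a function of $\Phi$. Its leading exponent at $\Phi_1=\Phi(1)\neq0$ is $-\frac12$, so $a\in-\frac12-\N$. Moreover, let $w_1,w_2$ be the two branches that meet there. Then $(G(w_1)-G(w_2))^2$ is a rational function of $\Phi$ whose only finite pole is $\Phi_1$.

For $m=2$ it has another singularity, at $(w_1,w_2)=(-1,2)$. For $m=1$ it has one at $(0,2)$ unless $b\in\N$. For $m=-2$ and $b\in\N$ it has one at $(-1,-1)$. For $m\notin\Z$, put $w_2=e^\vartheta w_1$, so that
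\[
w_1^m=(m+1)(1-e^\vartheta)/(1-e^{(m+1)\vartheta}).
\]
A circuit around $\vartheta=2\pi i$ multiplies $\Phi$ by $e^{2\pi i/m}$ and both values of $G$ by one constant. The pole must be preserved, so $1/m\in\Z$. Q.E.D.

\begin{lemma}\label{iso}
\begin{enumerate}
\item Let $S(\theta)/r^2$ be admissible, with $S$ meromorphic and either real or even. Then $S\to0$ as $\theta\to\pm i\infty$.
\item Let $F\ne0$ be a sum of $z$-terms and $G\ne0$ a sum of $w$-terms, all of degree $\mu>-2$. Suppose that $G=\bar F$ or $\mu\le-\frac12$. If $A_F\cdot A_G\,dt$ has constant periods on lines, then either $\mu=-\frac32$, or $\mu=-\frac12$ and $F$ is a monomial.
\item If $F$ is as in (ii) and $F+\bar F$ is admissible, then $F=cz^{-1/2}$.
\end{enumerate}
\end{lemma}

\pf (i) With $Q=\frac12L_3^2+S$, the trajectories are $1/r=c\cos\int\varpi$, where $\varpi=\sqrt{Q/(Q-S)}\,d\theta$. So $i\varpi$ is the logarithmic differential of an algebraic function. It must have poles, with rational residues. For generic $Q$, poles occur only at those ends $\theta=\pm i\infty$ where $S$ has a finite limit $S_0$. The residue there is proportional to $\sqrt{Q/(Q-S_0)}$, so $S_0=0$. By symmetry this holds at both ends.

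(ii) Write $F=\sum f_b\binom\mu bz^{\mu-b}w^b$ and $G=\sum g_b\binom\mu bw^{\mu-b}z^b$. On the line $z=\rho e^{i\vartheta}s$, $w=\rho e^{-i\vartheta}(1-s)$, the Pochhammer period is a nonzero multiple of
\[
\frac{\rho^{2\mu+1}}{\Gamma(2\mu+2)}\sum f_bg_{b'}J_{bb'}e^{2i(b'-b)\vartheta},\qquad
\sum J_{bb'}u^bv^{b'}=\frac{(1+uv)(1-uv)^{2\mu+1}}{[(1-u)(1-v)]^{\mu+2}} .
\]
This follows by applying (\ref{beta}) to the generating functions $(z+uw)^\mu$ and $(w+vz)^\mu$. For $\mu\le-\frac12$ all $J_{bb'}$ are positive, and the claim follows from the extreme Fourier modes. For $G=\bar F$ the zero mode is positive, because Euler's transformation gives
\[
\sum J_{bb}u^b=\frac{1+u}{(1-u)^2}\,{}_2F_1(-\mu-1,-\mu-1;1;u).
\]
This excludes $\mu>-\frac12$.

(iii) By (ii), $\mu$ is $-\frac12$ or $-\frac32$. In both cases $F$ is a monomial; for $\mu=-\frac32$ this follows by applying Lemma \ref{mono}(i) to the dominant term as $z\to0$. Up to a rotation and a factor, the potential is then $r^\mu\cos n\theta$ with $n=2b-\mu$. At $E=0$, the variational equation along $\theta=0$ has solutions $r^\sigma$ with $(2\sigma+\mu)(\sigma-1)=-n^2$. Real exponents require $8n^2\le(\mu+2)^2$, so $n=\frac12$. Q.E.D.

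\section{Potentials with a branch line}

\begin{theorem}\label{branch}
A nonseparable superintegrable potential with a branch line has the form (\ref{fam}).
\end{theorem}

The line may be complex. It is enough to establish separation in complex coordinates, since the real and imaginary parts of an integral are integrals. We first show that a separated limit with a branch point forces separation.

\begin{lemma}\label{sep}
Let $V$ be admissible and let $u$ be branched at $0$. Then $V$ is separable in each of the following cases:
\begin{enumerate}
\item $V=V_0(y)+u(x)+o(1)$ as $y\to\infty$, with $V_0=O(y^2)$;
\item $r^2V=u(\theta)+o(1)$ as $r\to0$.
\end{enumerate}
\end{lemma}

\pf In case (i), put $\rho=y$ and $\tau=t$. In case (ii), write $x$ for $\theta$, and put $\rho=1/r$ and $d\tau=dt/r^2$. After rescaling $\rho$, the limit is
\[
x''=-u'(x),\qquad \rho''=-\omega^2\rho .
\]
Here $\omega$ is constant in case (i). In case (ii), $\omega^2=2Q$, where $Q=\frac12x'^2+u$.

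Let $\alpha$ be the lowest nonzero exponent of $u$, and suppose $\alpha\ge2$. If $\alpha=2$, compare two branches of $u$ for small oscillations. The first branched term $x^\beta$ has a nonconstant period, since $\int_0^\pi\sin^\beta\tau\,d\tau>0$. If $\alpha>2$, the variational equation has the solution $\tau$. This is algebraic in $\rho$ only if $\omega=0$ on that trajectory, and then Lemma \ref{sing}(i) is contradicted. So $\alpha<2$, and by Lemma \ref{sing} the limit $x\to0$ is (\ref{par}) with $n\ge2$.

Suppose that $V$ is not separable. Then the expansion of $V$, or of $r^2V$, has a first further term $\rho^\mu W(x)$ with $W$ nonconstant and $\mu<0$. By Lemma \ref{lim}(ii) applied to $Q$, the differential $\rho^\mu dW$ has no periods. Pass to the limit $x\to0$ near a simple zero $\tau_0$ of $\rho$. We find that
\[
(\tau-\tau_0)^\mu\,dG,\qquad G=(1-s^2)^b,\qquad \tau=\int_1^s(1-s^2)^{n-1}ds,
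\]
has no periods, for some $b\ne0$ and all $\tau_0$.

Near $s=1$ we have $G=c\tau^{b/n}(1+c'\tau^{1/n}+\cdots)$ with $cc'\ne0$. So $G(\tau)$ is branched there, and likewise at $s=-1$. By Lemma \ref{B}(i), only finitely many exponents in this series are not integers. Let $s_1(\tau)$ be the real branch running from $1$ to $-1$, and let $s_2(\tau)$ be its continuation around $\tau=0$. Then $G(s_1)-G(s_2)$ is a finite sum of powers of $\tau$, so it is regular at $\tau(-1)$.

On the other hand, the polynomial $\tau(s)$ has only two critical values, so the preimage of the segment joining them is a tree. Hence $s_2$ does not end at $\pm1$. Thus $G(s_2)$ is regular at $\tau(-1)$ while $G(s_1)$ is not, a contradiction. Q.E.D.

\medskip
\noindent{\bf Proof of Theorem \ref{branch}.} Let $\ell=\{x=0\}$ be a branch line, and write $V=\sum c_\gamma(y)x^\gamma$.

\step{Step 1: the $c_\gamma$ with $\gamma\notin\Z$ are polynomials.} Apply Lemma \ref{lines} to the lines $x=\epsilon(y-y_1)$. It shows that $c_\gamma(y)(y-y_1)^\gamma dy$ has no periods. Suppose that $c_\gamma$ is singular at a finite point. By Lemma \ref{B}(i), the expansion of $V$ at that point has a term of degree at most $-2$ that is branched along $\ell$. If the expansion begins in degree $-2$, then $V$ is separable by Lemma \ref{sep}. Otherwise it begins with $z^aw^b$, $a\ne b$, by Lemma \ref{low}. This term exerts a force across $\ell$, which contradicts the tangency rule.

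\step{Step 2: growth along $\ell$.} Expand $V=\sum y^\mu u_\mu(x)$ as $y\to\infty$. Let $N$ be the largest exponent. Let $M$ be the largest one for which $u=u_M$ is nonconstant. By Step 1, $M\ge0$.

Suppose $N>2$ and $N\ge M+2$. The region $1\ll|x|\ll|y|$ meets no singular line, so $V$ has there a convergent expansion in monomials $x^\gamma y^\mu$. Those with $\gamma\ne0$ have $\mu\le N-2$. Consider the highest homogeneous part. If its degree is $N$, it contradicts Lemma \ref{high}. If its degree is greater, it vanishes on $x=0$ to an order greater than two, which contradicts Lemma \ref{sing}(i). So $N\le2$ or $N<M+2$.

If $M=0$, then $u$ contains all the branched terms, and Lemma \ref{sep} applies. Hence $M>0$ and $N<M+2$. With $E\sim y^{M+2}$ we obtain the narrow limit
\begin{equation}\label{strip}
x''=-t^Mu'(x).
\end{equation}

\step{Step 3: the function $u$.} At any point of its Riemann surface, $u$ behaves, up to an additive constant, like a power $\alpha\ne0$ of $x-x_0$, or of $x$ if $x=\infty$. Rescaling (\ref{strip}) gives $x''=-ct^Mx^{\alpha-1}$. Short intervals of $t$ give the autonomous equation, so $\alpha\in\Lambda$.

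Let $\alpha\ne1$. Comparison with free motion shows that $t^M(t-t_1)^\alpha dt$ has no periods. Thus $\alpha\ne-2$ and $M\in\N$. There is a solution $x=Ct^b$ with $b=(M+2)/(2-\alpha)$. Its variational equation is $t^2\eta''=(\alpha-1)b(b-1)\eta$, and real exponents require
\[
4(1-\alpha)b(b-1)\le1 .
\]
For $M\ge2$ we have $b\ge\frac32$ and $\alpha\le\frac12$, so this fails. For $M=1$ it reads $13\alpha^2-4\alpha-8\ge0$, which leaves $\alpha=-\frac23$.

So $\alpha\in\{1,-\frac23\}$ everywhere. The solutions of $x''=-u'(x)$ are algebraic as well, so Lemma \ref{B}(i) applies to $dx/du$ with $\gamma=-\frac12$. Over finite $u$, therefore, $dx/du$ has no zeros, and its only singularities are $j$ simple ramification points where it has poles of order five. Let $d$ be the number of sheets over the $u$-line. At $u=\infty$ each sheet behaves like $1$ or $u^{-5/2}$, so $j\le d/2$. The Riemann--Hurwitz formula gives $2d-2\le j+d-1$. Hence $d\le2$, and $u$ is either linear or $c(x-x_0)^{-2/3}+c'$.

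Wherever $u$ is regular we have $u'\ne0$. The corresponding line is not a branch line, by the tangency rule, and it is not a mirror. Thus $M=1$ and $u=g_1x^{-2/3}+c'$, and no other line parallel to $\ell$ is singular for this expansion. By Lemma \ref{sing}(iii) and Step 1,
\begin{equation}\label{split}
V=W+B_1+B_2,\qquad B_1=x^{-2/3}(g_1y+v_1(x^2)),\qquad B_2=x^{2/3}v_2(x^2).
\end{equation}
Here $v_1,v_2$ are polynomials, and $W$ is even in $x$ and holomorphic along $\ell$. The same description applies to every branch line on every sheet.

\step{Step 4: $W$ is a polynomial.} Continuation around $\ell$ multiplies $B_1$ and $B_2$ by the two primitive cube roots of unity and gives three branches of $V$. Suppose that a continuation of $W$ is singular along a nonisotropic line $\ell'\ne\ell$. Then all three branches are series in the power $2/3$ of the distance from $\ell'$. So $B_1$ is symmetric about $\ell'$, which is false.

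The variation of any branch around $\ell$ lies in the isotypic components of $x^{\pm2/3}$ for the monodromy group. The function $W$ has no part in these components, so it is unbranched along $\ell$ on all sheets. It has no pole there, since a mirror is unbranched. Thus $W$ can be singular only on isotropic lines.

Suppose that such a line meets $\ell$ at a point $P$. Let $W_\mu$ be the lowest nonpolynomial homogeneous term of $W$ at $P$. It is a sum of monomials, symmetric in $z$ and $w$. Lemmas \ref{low} and \ref{iso}(i) give $\mu>-2$. Let $z^aw^b$ be its monomial with the least noninteger $a$. Then $b\in\N$ or $b=-\frac12$.

Combining the second periods (\ref{two}) of the three branches, we see that
\[
(2A_W\cdot A_{B_1}+A_{B_2}\cdot A_{B_2})\,dt
\]
has constant periods. Take lines $z=\epsilon(w-w_1)$, and the commutator of a loop around $z=0$ with a loop around both $w=0$ and $x=0$. For $z\ll w$, the lowest term of $B_1$ at $P$ is a multiple of $w^\alpha$, with $\alpha=-\frac23$ or $\frac13$. After an integration by parts, the leading term of the period is a nonzero multiple of
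\[
\epsilon^{a+1/2}\oint w^{\alpha+b+1}(w-w_1)^{a-1}dw .
\]
By (\ref{beta}) this is nonconstant unless $\mu=-\frac43$. In that case $W_\mu$ is the first term of $V$ at $P$, so it is admissible. This contradicts Lemma \ref{iso}(ii).

\step{Step 5: the remaining terms.} We now have $V=g_1(y-y_0)x^{-2/3}+v(x^{2/3})+V_0(y)$, with polynomials $v$ and $V_0$, and $\deg V_0\le2$. By Lemma \ref{sing}(i), the highest homogeneous part cannot be a power greater than one of a single coordinate. So either $v$ and $V_0$ are both at most linear, or the highest part is proportional to $x^2+\rho^2y^2$, where $\rho\ne0$ must be rational.

Consider the second case. Translate $y$ to remove the linear term, and compare $V$ with the oscillator. A term $x^\beta$ with $\beta>-1$, $\beta\notin\Z$, has nonconstant periods, so $x^{4/3}$ and $x^{2/3}$ are absent. Next compare $V$ with $\lambda^{-2}V(\lambda x,\lambda y)$, where $\lambda^{1/3}=e^{2\pi i/5}$. This gives $y_0=0$. At a critical point of $x^2+\rho^2y^2+cyx^{-2/3}$, the Hessian has trace $\frac{16}3+2\rho^2$ and determinant $\frac{40}3\rho^2$. Since $\frac{40}3$ is not a rational square, the frequencies are incommensurable. So this case is not admissible.

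In the first case $\ell$ is the only singular line of the real potential $V$, so it is real. Then $V$ has the form (\ref{fam}) in real coordinates. Q.E.D.

\section{Potentials without branch lines}

\begin{theorem}\label{nobranch}
A superintegrable potential without branch lines is separable.
\end{theorem}

Throughout this section $V$ is such a potential. The reflection in a mirror takes a branch of $V$ to a branch, so it permutes the finitely many mirrors. The mirrors therefore pass through one point at equal angles. Their set is invariant under conjugation, so they are real.

\subsection{Local and global form}

A \emph{centre} is the real point of a singular isotropic line. The monodromy of $V$ is an action of $\pi_z\times\pi_w$, the product of the fundamental groups of the punctured $z$- and $w$-lines. The exponents of a branch along $z={\rm const}$ do not change under $\pi_w$. Hence they all occur on \emph{real sheets}, by which we mean those reached along real paths.

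At a centre, on a real sheet, Lemma \ref{low} and the remarks before Lemma \ref{mono} give
\begin{equation}\label{loc}
V=S(\theta)/r^2+k/r+F+\bar F+\text{a holomorphic function},
\end{equation}
where $F$ is a series of $z$-terms of degree greater than $-2$. By Lemma \ref{iso}(i), $S/r^2$ expands for $z\ll w$ in monomials $z^{s-1}w^{-s-1}$ with $s>0$. Apply Lemma \ref{mono}(i) to the dominant term as $z\to0$. It follows that \emph{all exponents along isotropic lines are greater than $-2$, and none equals $-1$}.

Let $M_z,M_w$ denote continuation around the two isotropic lines through a point $P$, real or not. We call $P$ \emph{active} if $(M_z-1)(M_w-1)V\neq0$ on some sheet. By the same remarks, this function is a finite sum of homogeneous terms of negative integer degree. Such functions span the part of the monodromy representation that is nontrivial on both factors. Therefore
\begin{equation}\label{glob}
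V=V^0+V^z+V^w+\sum_{P,\chi}V_{P,\chi}.
\end{equation}
Here $V^0$ is rational, $V^z$ is invariant under $\pi_w$, and $V^w$ is invariant under $\pi_z$. The function $V_{P,\chi}$ is branched only on the two isotropic lines through $P$. There $M_z$ and $M_w$ multiply it by roots of unity $\chi\ne1$ and $\chi^{-1}$.

The components that we need have the form
\begin{equation}\label{comp}
V_{P,\chi}=k/r+T'(\theta)/r^2,
\end{equation}
where $T$ has the same multiplier $\chi$. Let $\mu_P$ be the lowest degree among the components at $P$.

\begin{lemma}\label{deg}
Let $P$ be active and lie on at most one mirror. Suppose that $\mu_P=-1$, or that $P$ is real. Then on every sheet, all $z$-terms and $w$-terms at $P$ have degree greater than $(\mu_P-1)/2$.
\end{lemma}

\pf The exponents exceed $-2$, so only a pure power of $z$ or $w$ can violate the bound. We may assume that the lowest such term is $z^a$.

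If $\mu_P=-2$, then $a\le-\frac32$, and $z^a$ is dominant for $w\sim z^{1/2}\to0$. If $\mu_P=-1$ and this sheet has no mirror through $P$, then $z^a$ is dominant when $z$ is slightly smaller than $w$. In both cases compare $V$ with $M_wV$. Lemma \ref{mono}(ii), with $z$ and $w$ interchanged, gives $1/a\in\Z$, which is false.

If $\mu_P=-1$ and there is a mirror, its pole is the dominant term, and behaves like $w^{-2}$ for $z\ll w$. Comparing $V$ with $M_zV$ contradicts the case $m=-2$ of Lemma \ref{mono}(ii). Q.E.D.

\subsection{Uniqueness of the centre}

\begin{lemma}\label{pair}
Let $V_1,V_2$ be nonzero components (\ref{comp}) at points $P_1,P_2$ that are not on a common isotropic line. Let $\mu$ be the lowest degree in $V_1$. Suppose that the degrees of a $z$-term and a $w$-term at $P_1$, taken from any sheets, always add up to more than $\mu-1$. Then $k_2=0$, and $T_2$ vanishes in the direction of $P_1$.
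\end{lemma}

\pf Take a line with direction angle $\vartheta$, at distance $s$ from the point $P$ of a component (\ref{comp}). Measure $t$ from the foot of the perpendicular. The primitive with multiplier $\chi$ is $A=\nabla\Psi$, where
\[
\Psi=k\operatorname{artanh}(t/r)-T(\theta)/s,\qquad t=r\cos(\theta-\vartheta),\quad s=r\sin(\theta-\vartheta).
\]
Differentiating $d\Psi/dt=V_{P,\chi}$ with respect to $\vartheta$ shows that $-\partial_\vartheta\Psi$ is a primitive of $A_\perp dt$.

Consider the part of $A\cdot A\,dt$ on which the monodromy acts by the product of the characters of $V_1$ and $V_2$. It has constant periods. By (\ref{glob}) it equals $2A_1\cdot A_2\,dt+\Omega$. Here $\Omega$ pairs $V^z$ with $V^w$, and the components at $(z_1,w_2)$ with those at $(z_2,w_1)$, where $P_i=(z_i,w_i)$. Take the Pochhammer loop around $z=z_1$ and $w=w_2$, that is, the regularized integral between these two points. Fix a generic $\vartheta$ and let the distance $s$ from $P_1$ tend to zero. Near $P_1$, the form $\Omega$ pairs $z$-terms with $w$-terms, so its integral is $o(s^\mu)$.

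Suppose first that $V_2$ is regular at $P_1$. The region $t=O(s)$ contributes $O(s^{\mu+1})$. For $t\gg s$, the leading part of $A_1$ is the normal vector of size $T_1(\vartheta)/s^2$, or $-k_1/s$ if $T_1=0$. So the period is a nonzero multiple of
\[
s^\mu\,\partial_\vartheta\Psi_2(P_1)+o(s^\mu).
\]
Hence $\Psi_2(P_1)$ does not depend on $\vartheta$, which is the assertion.

Otherwise $V_2=g/y^2+O(1)$ near $P_1$, where $y=0$ is the line $P_1P_2$ and $g\neq0$. The period is then dominated by the integral of $A_1\cdot A_{g/y^2}\,dt$ from $z=z_1$ to $t=\infty$, which has order $s^{\mu-1}$. The pole corresponds to $T=g(\cot\vartheta-\cot\theta)$. For $\mu=-2$ and $\mu=-1$ respectively, the leading differential is
\[
s^{-4}d(tT_1T)-s^{-3}T_1'T'd\theta,\qquad -\frac{k_1g}{s^2\sin\vartheta}\,d\Big(\frac ry\Big).
\]
The integrals are $s^{-3}\int^\vartheta T_1T''d\theta$ and $-k_1g/(s\sin\vartheta)^2$. Neither vanishes, so this case cannot occur. Q.E.D.

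\begin{lemma}\label{inactive}
Suppose that a centre $O$ is not active and lies on at most one mirror. Then $V=cz^{-1/2}+\bar cw^{-1/2}+{\rm const}$.
\end{lemma}

\pf Take any real sheet that is singular along $z=0$. In (\ref{loc}) we have $k=0$ and $F\ne0$, and $S/r^2$ is at most the pole of one mirror. Such a pole is excluded as at the end of the proof of Lemma \ref{deg}. The Pochhammer period of $A\cdot A\,dt$ comes only from $F$ and $\bar F$. By Lemma \ref{iso}(ii), the lowest part of $F+\bar F$ has negative degree. It is then dominant, and by Lemma \ref{iso}(iii) the lowest part of $F$ is a multiple of $z^{-1/2}$.

Write $F=c(w)z^\alpha+\cdots$ as $z\to0$, and let $\Phi\sim w^{1/2}$ be the termwise primitive of $\bar F(0,w)$. On the lines $z=\epsilon(w-w_1)$, the leading term of the same period is a multiple of $\oint c\,\Phi\,(w-w_1)^{\alpha-1}dw$. By Lemma \ref{B}(i), all exponents of $c\,\Phi$ are at most $-\alpha$. Since $z^{-1/2}$ is the only term of $F$ of degree at most $-\frac12$, this gives
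\begin{equation}\label{cphi}
\alpha=-\tfrac12,\qquad c(w)\Phi(w)={\rm const}\cdot w^{1/2}.
\end{equation}
In particular, the exponents along both isotropic lines through $O$ are at least $-\frac12$ on all sheets.

No point $P$ of these lines is active. Indeed, at such a point we would have $\mu_P\ge-2$. Take a component $V_1$ of degree $\mu_P$ and its conjugate $V_2$ at $\bar P$. The degree condition of Lemma \ref{pair} follows from the bounds on the exponents if $\mu_P=-2$, and from Lemma \ref{deg} if $\mu_P=-1$. If $T_2$ has poles, they lie on a real mirror through $\bar P$, which also passes through $P$. If it has none, the bounds on the exponents leave room for only one monomial in $T_2$. Either way the conclusion of Lemma \ref{pair} fails.

By Lemmas \ref{lines} and \ref{B}(i), it follows that $F$ is polynomial in $w$ and $\bar F$ is polynomial in $z$. By (\ref{cphi}), a zero of $c$ would give $\bar F$ a pole of order at least two on an isotropic line. So $c$ is constant.

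Now compare $V$ with the admissible potential $cz^{-1/2}+\bar cw^{-1/2}$. After scaling, put $z=\xi^2$, $w=\eta^2$ and $dt=\xi\eta\,d\tau$. The trajectories are
\[
\xi=1+\rho\cos\tau,\qquad \eta=1+\rho^{-1}\cos\tau+R\sin\tau .
\]
A first nonconstant difference gives a real homogeneous sum of terms $\xi^i\eta^jd\tau$. In each term $i,j>0$, and at least one of $i,j$ is an odd integer. Let $R\to\infty$.

If the degree $i+j$ is not an integer, use the Pochhammer loop around the zeros of $\eta$. The largest noninteger $j$ contributes $R^j\int_0^\pi\xi^i\sin^j\tau\,d\tau$, which is not constant.

If the degree is an integer, average over $\tau$. Let the largest $j$ be $2b$ or $2b+1$; by reality $b\ge1$. Only $\xi^{i+1}\eta^{2b}$ and $\xi^i\eta^{2b+1}$ contribute to $R^{2b}$. For even $l$, put $m_l=\langle\cos^l\tau\sin^{2b}\tau\rangle$. Their coefficients of $\rho^lR^{2b}$ are
\[
\binom{i+1}{l}m_l\qquad\text{and}\qquad(2b+1)\binom il\frac{i+2b+2}{l+2b+2}\,m_l .
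\]
If both terms occur, then $i\ge2$, and the ratios of these coefficients for $l=0$ and $l=2$ differ. So the period is never constant, and there is no difference. Q.E.D.

\begin{lemma}\label{one}
There is at most one centre.
\end{lemma}

\pf Suppose there are several. Then two of them lie on at most one mirror each. For if one centre lies on several mirrors, the rotations about it produce copies of any other. By Lemma \ref{inactive} both are active, and by Lemma \ref{deg} we can apply Lemma \ref{pair}. The function $T_2$ tends to zero at $\pm i\infty$, and has at most simple poles on one line, say $\sin\theta=0$. So $T_2=ce^{i\nu\theta}/\sin\theta$. This has no zeros unless $c=0$, and then $k_2\neq0$. Lemma \ref{pair} is contradicted. Q.E.D.

\subsection{Proof of Theorem \ref{nobranch}}

If the highest homogeneous part of $V$ is $r^\kappa$ times a real trigonometric polynomial, then $\kappa\le2$. This is Lemma \ref{high}, applied in a direction where the absolute value of that polynomial is largest.

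Suppose there is no centre. Then $V$ is the sum of the poles on its mirrors and a polynomial of degree at most two that is invariant under the reflections. It separates in Cartesian coordinates if there are at most two mirrors, and in polar coordinates otherwise.

Suppose there is one centre. All mirrors pass through it, and $M_zV\ne V$. The sum (\ref{loc}) is finite. Call its polynomial part $U$, dropping the constant. Then $\deg U\le2$, and by Lemma \ref{iso}(iii) the highest part of $V$ can come from $F$ only if it is $cz^{-1/2}+\bar cw^{-1/2}$. There are three cases.

\step{Case 1: the quadratic part of $U$ is not a multiple of $r^2$.} It behaves like $w^2$ for $z\ll w$. Comparing $V$ with $M_zV$ at infinity contradicts the case $m=2$ of Lemma \ref{mono}(ii).

\step{Case 2: the quadratic part is a nonzero multiple of $r^2$.} Compare $V$ with $U$ at infinity. The trajectories are the ellipses $z=\rho\sin t$, $w=\rho^{-1}\sin t+R\cos t$. The first difference is not $k/r$, whose average over real ellipses is unbounded. Suppose it has noninteger degree $\mu$. Its Pochhammer period around $t=0,\pi$ comes from the $z$-terms $f_bz^{\mu-b}w^b$ alone. As $R\to0$, it tends to a nonzero multiple of $\sum f_b\rho^{\mu-2b}$, which is not constant.

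So $V=U+S/r^2$. If $U$ had a linear part, $w$ would be dominant for $z\to0$, $w\to\infty$ with $w$ large enough. Comparing $V$ with $M_zV$ would then contradict the case $m=1$ of Lemma \ref{mono}(ii). Hence $V$ separates in polar coordinates.

\step{Case 3: $U$ is linear or zero.} The dominant term as $z\to0$ is never a pure power $z^a$ with $a<-1$. This follows by comparing $V$ with $M_wV$, as in Lemma \ref{deg}. If $U=0$ and all terms of $F$ have degree less than $-1$, they are pure powers. Then $F=0$, and $V$ separates in polar coordinates.

Otherwise the highest part is $U$ or $cz^{-1/2}+\bar cw^{-1/2}$. It has the further limit $w$ or $w^{-1/2}$. Compare $V$ with $M_z^2V$. The first assertion of Lemma \ref{mono}(ii) shows that they coincide. So all exponents lie in $\frac12\Z$, and $S$ has period $2\pi$.

A part of $F$ of degree $\frac12$ would give the highest term in the Pochhammer period of $A\cdot A\,dt$. Lemma \ref{iso}(ii) excludes this. So $F$ is a combination of $z^{-1/2}$, $z^{-3/2}w$ and $z^{-3/2}$. The second is excluded by Lemma \ref{mono}(i), and then the third by the preceding remark. Thus
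\[
V=U+cz^{-1/2}+\bar cw^{-1/2}+k/r+S(\theta)/r^2 .
\]
Every mirror is a symmetry axis of the highest part. We can therefore choose the axes so that $U$ is a multiple of $x$ and the poles of $S$ lie in $\pi\Z$. Since $S\to0$ at $\pm i\infty$,
\[
S=g/\sin^2(\theta/2)+g'/\cos^2(\theta/2).
\]
Then $rV$ is the sum of a function of $r+x$ and a function of $r-x$. So $V$ separates in parabolic coordinates. Q.E.D.

\medskip
Theorems \ref{family}, \ref{branch} and \ref{nobranch} together prove Theorem \ref{main}.

\section{Conclusions}

Theorems \ref{main} and \ref{family} contain the results of this article. In the real Euclidean plane, classical superintegrability of any order implies separation of variables, except for the potentials (\ref{fam}) that satisfy (\ref{res}). These exceptions are linear oscillators in disguise, as (\ref{Z}) shows, and they occur at arbitrarily high order.

Separability was adopted in \cite{PW15} and in later work because it makes the determining equations tractable. In classical mechanics we now know exactly what this assumption leaves out. What remains is a problem about functions of one variable. We have not listed its solutions here; many are given in \cite{Gravel,TW,EWY,GT}.

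The classification does not cover quantum mechanics. There the potentials need not be algebraic, since Painlev\'e transcendents occur \cite{MW}, so Lemma \ref{alg} has no direct analogue. It would be interesting to know whether the quantum version of (\ref{fam}) is again the only nonseparable case. The same question can be asked on the sphere, and in the complex and pseudo-Euclidean planes, where further families are known \cite{MPT}.

\end{document}
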